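\documentclass[10pt,onecolumn,draftcls,journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\rd}{{\rm rd}}

\begin{document}

\title{Wild ramification of bounded depth, Martinet's constant and the coding gain of space-time lattice codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Odlyzko bounds limit the coding gain of multiblock codes built from number fields and division algebras. Infinite towers of small root discriminant show how closely these limits can be approached, and the record towers have so far come from tame ramification. In this paper we show how to use wild ramification instead. For an unramified $2$-adic field of degree $f$, we keep $f$ ramified generators and force the ramification to have depth at most $1+\epsilon$ with only $O(f\log(1/\epsilon))$ relations. The result is a criterion for infinite towers that involves neither class groups nor primes of small norm. We use it to obtain a totally complex field with an infinite Hilbert class field tower and root discriminant less than $69.51$. The previous record was $78.43$, and the lower bound under the generalized Riemann hypothesis is $44.76$. No machine computation is needed. The tower gives multiblock codes with improved asymptotic coding gain for every number of antennas.
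\end{abstract}

\section{Introduction}

Let $L\subset M_{n\times nm}(\C)$ be a lattice of rank $2mn^2$, and write its elements as $X=(X_1,\dots,X_m)$ with square blocks $X_i$. The \emph{normalized minimum determinant} of $L$ is
\begin{equation}\label{delta}
\delta(L)=vol(L)^{-1/2n}\inf_{X\in L,\,X\neq 0}\ \prod_{i=1}^m|\det X_i|.
\end{equation}
It governs the worst pairwise error probability when $n$ antennas transmit over $m$ independently faded Rayleigh blocks. The number $\delta(L)^{2/mn}$ scales like signal power, and we call it the \emph{coding gain}.

The standard lattices with $\delta(L)>0$ come from orders in division algebras over a totally complex field $K$ of degree $2m$. Their coding gain is at most $2/\rd(K)$, where $\rd(K)=|d(\OO_K/\Z)|^{1/[K:\Q]}$ is the root discriminant. As the number of blocks grows, we are therefore led to \emph{Martinet's constant}
$$
\alpha=\liminf_{m\to\infty}\ \min\{\rd(K): K \text{ totally complex},\ [K:\Q]=2m\},
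$$
and to two problems.
\begin{itemize}
\item[1] Bound $\alpha$ from below, and so limit the performance of these codes.
\item[2] Bound $\alpha$ from above, and so construct good codes.
\end{itemize}

The first problem is the subject of the Odlyzko bounds \cite{Odlyzko}. Under the generalized Riemann hypothesis (GRH) they give $\alpha\geq 8\pi e^{\gamma}=44.76\ldots$. These bounds were applied to single antenna codes in \cite{BOV}. Linowitz, Satriano and Vehkalahti \cite{LSV} extended them to division algebras and proposed them as a benchmark for code design. Luzzi and Vehkalahti \cite{LV} then showed that any solution of the second problem gives codes within a constant gap of capacity. The gap is determined by the root discriminant of the center.

Progress on the second problem has been slow. Golod and Shafarevich \cite{GS} proved that $\alpha$ is finite, and Martinet \cite{Martinet} obtained $\alpha<92.37$ in 1978. Hajir and Maire \cite{HM1,HM2} allowed tame ramification and reached $82.11$. Hajir, Maire and Ramakrishna \cite{HMR} cut such towers by powers of inertia elements and reached $78.43$, which is the smallest published value known to us. We will prove that
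\begin{equation}\label{record}
\alpha\leq 2^{415/256}\cdot 3^{35/18}\cdot 19^{1/3}<69.51.
\end{equation}
On the logarithmic scale this removes more than a fifth of the remaining distance to the GRH bound. We do not close that distance, and we do not improve the corresponding constant for totally real fields.

The bound \eqref{record} is an application of a general theorem on wild ramification. Wild towers whose ramification has bounded depth were studied in \cite{HM3}. They have bounded root discriminant, but the Golod--Shafarevich inequality is hard to apply to them, because the local Galois groups with bounded ramification are in general not finitely presented \cite{Gordeev}. One can instead force the local groups to be abelian, as is done in \cite{HMR}. For a local field of degree $f$ this costs about $f^2/2$ relations. We show that a number of relations \emph{linear} in $f$ is enough. The relations are imposed on the group algebra rather than on the group.

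Our local construction draws on several earlier ideas. Abrashkin \cite{Abrashkin} described the ramification filtration in characteristic $p$, modulo commutators of length $p$, by means of a Frobenius equation. His formulas suggested the relations used below, although we need $p=2$ and no bound on the nilpotency class. Our way of bounding ramification is in the spirit of Fontaine \cite{Fontaine} and of Abbes and Saito \cite{AS}. We return to characteristic zero through Deligne's close local fields \cite{Deligne} and the Artin--Schreier equations of MacKenzie and Whaples \cite{MW}. The idea of cutting a tower by deep relations is from \cite{HMR}.

Section \ref{motivation} explains the link between towers and codes, and Section \ref{prelim} states the results we quote. Section \ref{bounding} contains the main theorems and the proofs of the two general ones. In Section \ref{guide} we apply them, prove \eqref{record} and return to minimum determinants.

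\section{Algebraic and coding theoretic motivation}\label{motivation}

We will use the following form of the construction of multiblock codes. See \cite{LSV,LV} for the lattices and \cite{Reiner} for the algebras.

\begin{proposition}\label{codes}
Let $K$ be totally complex of degree $2m$, let $P_1\neq P_2$ be prime ideals of $K$, and let $n\geq1$. There is a $K$-central division algebra of degree $n$ whose maximal orders $\Lambda$ satisfy
$$
|d(\Lambda/\Z)|=(N(P_1)N(P_2))^{n(n-1)}\,|d(\OO_K/\Z)|^{n^2}.
$$
Such an order embeds in $M_{n\times nm}(\C)$ as a lattice $L$ of rank $2mn^2$, minimum determinant $1$ and volume $2^{-mn^2}|d(\Lambda/\Z)|^{1/2}$. Hence
\begin{equation}\label{gain}
\delta(L)^{2/mn}=\frac{2}{\rd(K)}\,(N(P_1)N(P_2))^{-(n-1)/2mn}.
\end{equation}
\end{proposition}

So we want fields of growing degree and small root discriminant, each with two primes of bounded norm.

The main theme of \cite{LSV} is that primes of small norm force the discriminant of a field to be large. The same effect limits tame constructions of towers. Over a totally complex field of degree $d$, about $d/2$ ramified generators are needed merely to compensate for the units. A tame prime of norm $q$ supplies one generator and costs a factor of at least $\sqrt q$ in the discriminant. Thus many small primes are needed, and fields close to the Odlyzko bounds do not have them. By contrast, an unramified prime of degree $f$ above $2$ supplies $f$ generators at a price of about $4$ each, however large $f$ is. If the accompanying relations can be controlled, then fields close to the Odlyzko bounds become usable as base fields.

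\section{Algebraic preliminaries}\label{prelim}

For a local field $F$ let $G_F$ be its absolute Galois group, and let $G_F^w$ be the ramification subgroups in the upper numbering.

\begin{definition}
A continuous homomorphism defined on $G_F$ has \emph{depth at most $u$} if it is trivial on $G_F^w$ for every $w>u$. We use the same term for Galois extensions of $F$.
\end{definition}

The different of a finite Galois extension of $F$ with group $G$ has valuation $\int_{-1}^\infty(1-|G^w|^{-1})\,dw$, in the normalization of $F$ \cite[Ch.~IV]{Serre}. Suppose that $K$ has degree $d$, and that a Galois extension $M/K$ is unramified outside a finite set $S$ and has depth at most $u_v$ at each $v\in S$. It follows that every number field $K'$ between $K$ and $M$ satisfies
\begin{equation}\label{rdbound}
\rd(K')\leq \rd(K)\prod_{v\in S}N(v)^{(1+u_v)/d}.
\end{equation}

Let $\FF_k=\F_2\langle\langle x_1,\dots,x_k\rangle\rangle$ be the algebra of non-commutative power series. It is isomorphic to the completed group algebra of a free pro-$2$ group of rank $k$. We write $\m$ for the maximal ideal of $\FF_k$ or of any of its quotients. A relation has \emph{degree at least $e$} if it lies in $\m^e$. All ideals are closed.

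\begin{theorem}[Golod--Shafarevich, Vinberg \cite{GS,Vinberg}]\label{GSV}
Let $J\subset\FF_k$ be generated by finitely many relations of degrees at least $e_1,e_2,\ldots\geq 1$. If $1-kt+\sum_i t^{e_i}<0$ for some $t\in(0,1)$, then $\FF_k/J$ is infinite.
\end{theorem}

Now let $K$ be totally complex of degree $d$, and let $S$ be a non-empty set of primes above $2$. Let $G_S$ be the Galois group of the maximal pro-$2$ extension of $K$ unramified outside $S$. Let $G_v$ be the maximal pro-$2$ quotient of $G_{K_v}$; it has $[K_v:\Q_2]+2$ generators. Choose minimal presentations $\Gamma\to G_S$ and $\Gamma_v\to G_v$ by free pro-$2$ groups, and lift the natural maps $G_v\to G_S$ to maps $\lambda_v:\Gamma_v\to\Gamma$.

\begin{theorem}[Shafarevich, Koch {\cite[Ch.~6 and 11]{Koch}}]\label{SK}
There is an integer $\beta\geq0$ with the following two properties. The group $\Gamma$ has rank
$$
\sum_{v\in S}([K_v:\Q_2]+1)-\frac d2+\beta .
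$$
The kernel of $\Gamma\to G_S$ is normally generated by the images under the $\lambda_v$ of the relations of the $G_v$, together with at most $\beta$ further elements.
\end{theorem}

Here $\beta$ is the dimension of the Kummer group usually denoted by $B_S$. It bounds the dimension of the kernel of $H^2(G_S,\F_2)\to\bigoplus_v H^2(G_v,\F_2)$, which is the number of further elements needed.

Finally, let $E$ be a local field with maximal ideal $\mathfrak p$. Its \emph{$j$-th truncation} consists of the ring $\OO_E/\mathfrak p^j$, the module $\mathfrak p/\mathfrak p^{j+1}$ and the natural map from the module to the ring. It is determined by $\OO_E/\mathfrak p^{j+1}$.

\begin{theorem}[Deligne {\cite[2.8 and 3.5]{Deligne}}]\label{Del}
The category of finite separable extensions of $E$ on which $G_E^j$ acts trivially is equivalent, by truncation, to a category defined in terms of the $j$-th truncation of $E$ alone. The equivalence is natural with respect to isomorphisms of local fields. If $E$ and $E'$ have isomorphic $j$-th truncations, then the resulting isomorphism $G_E/G_E^j\cong G_{E'}/G_{E'}^j$ respects the upper numbering.
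\end{theorem}

\section{Bounding the root discriminant of a wildly ramified tower}\label{bounding}

For integers $\kappa\geq2$ and $c\geq3$ put
$$
u(\kappa,c)=1+2^{-\kappa}+2^{2-\kappa-c}.
$$
Note that $1<u(\kappa,c)<3/2$. Our main results are the following three theorems. The first is local, the second is a general criterion, and the third is the new bound.

\begin{theorem}\label{local}
Let $F$ be the unramified extension of $\Q_2$ of degree $f$, and let $\kappa\geq2$ and $c\geq3$. There is a quotient $R$ of $\FF_{f+1}$, defined by $\kappa f$ relations of degree at least $2$ and $cf$ relations of degree at least $3$, and a continuous homomorphism
$$
\rho:G_F\to 1+\m\subset R^\times
$$
such that $\rho$ has depth at most $u(\kappa,c)$ and the image of $\rho$ spans a dense subspace of $R$.
\end{theorem}

\begin{theorem}\label{criterion}
Let $K$ be a totally complex field of degree $d$. Let $S$ be a set of primes above $2$ that are unramified over $\Q$, with residue degrees $f_v$. For each $v\in S$ choose $\kappa_v\geq2$ and $c_v\geq3$, and put $u_v=u(\kappa_v,c_v)$. Suppose that for some $t\in(0,1)$
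\begin{equation}\label{crit}
1+\frac d2\,t<\sum_{v\in S}f_v\,(t-\kappa_vt^2-c_vt^3).
\end{equation}
\begin{enumerate}
\item There is an infinite pro-$2$ extension $M/K$, unramified outside $S$ and of depth at most $u_v$ at each $v\in S$. Every number field between $K$ and $M$ has root discriminant at most
$$
\rd(K)\cdot 2^{\frac1d\sum_{v\in S}f_v(1+u_v)}.
$$
\item If also $(f_v+1)t<1$ for all $v\in S$, then $M$ can be chosen so that the decomposition groups at the primes in $S$ are finite.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main}
There is a totally complex number field with an infinite Hilbert $2$-class field tower and root discriminant at most
$$
2^{415/256}\cdot3^{35/18}\cdot19^{1/3}<69.51 .
$$
\end{theorem}

We first construct $R$ and $\rho$ in characteristic $2$. Put $q=2^f$ and $F'=\F_q((z))$, and let $v$ denote the valuation on an algebraic closure of $F'$ with $v(z)=1$. On a tensor product $A\otimes_{\F_2}B$ with $B$ commutative, let $\sigma$ act trivially on $A$ and by squaring on $B$.

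Name the variables of $\FF_{f+1}$ as $x_1,\dots,x_f,y$. Choose an $\F_2$-basis $b_1,\dots,b_f$ of $\F_q$ and an element $b_0\in\F_q$ of absolute trace $1$. In $\FF_{f+1}\otimes\F_q$ define
$$
X=X_0=\sum_{a=1}^f x_a\otimes b_a,\qquad Y=1+y\otimes b_0,
$$
and for $s\geq1$ define
$$
P_s=\sigma^{-1}(Y)\sigma^{-2}(Y)\cdots\sigma^{-s}(Y),\qquad X_s=P_s\,\sigma^{-s}(X)\,P_s^{-1}.
$$
Next put
$$
Q_s=1+X_sz^{-2^{-s}},\qquad \Omega_0=X_0,\qquad \Omega_s=Q_s\,\Omega_{s-1}\,Q_s .
$$
Thus $\Omega_s$ is a polynomial in $z^{-2^{-s}}$, and its non-constant coefficients lie in $\m^2\otimes\F_q$. For $s\geq\kappa$ let $C_s$ be the coefficient of $z^{-2^{-\kappa}}$ in $\Omega_s$. Set $N=\kappa+c-1$ and consider the elements
\begin{align}
&X_0^2, &&X_sX_0-X_0X_s\quad(1\leq s<\kappa),\label{rel2}\\
&X_\kappa X_0X_\kappa, &&X_sC_{s-1}-C_{s-1}X_s\quad(\kappa<s\leq N).\label{rel3}
\end{align}
The $\kappa$ elements \eqref{rel2} lie in $\m^2\otimes\F_q$, and the $c$ elements \eqref{rel3} lie in $\m^3\otimes\F_q$. Each has $f$ coordinates in the basis $b_1,\dots,b_f$. We let $R$ be the quotient of $\FF_{f+1}$ by all these coordinates. Then \eqref{rel2} and \eqref{rel3} vanish in $R\otimes\F_q$, and $R$ has the number of relations required in Theorem \ref{local}.

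Put
$$
\Phi=Y(1+X/z).
$$
The equation
\begin{equation}\label{lang}
\sigma(V)=\Phi V,\qquad V\equiv1\pmod\m,
\end{equation}
can be solved modulo successive powers of $\m$. Each step is a system of Artin--Schreier equations, so the coordinates of $V$ lie in the separable closure of $F'$. For $g\in G_{F'}$ the element
$$
\rho'(g)=V^{-1}g(V)
$$
is fixed by $\sigma$ and hence lies in $R$. This defines a continuous homomorphism $\rho':G_{F'}\to1+\m$.

Modulo $\m^2$, the coordinates of $\rho'-1$ are the Artin--Schreier characters of $b_1/z,\dots,b_f/z$ and $b_0$. These are linearly independent, so the elements $\rho'(g)-1$ span $\m/\m^2$. The span of the image of $\rho'$ is a subalgebra, and it is therefore dense in $R$.

\subsection{Three technical propositions}

The depth of $\rho'$ can be checked modulo each power of $\m$. In the first two propositions we therefore replace $R$ by a finite quotient $R/\m^\ell$. We extend $v$ to tensor products with $R$ by taking the minimum over the coordinates in an $\F_2$-basis of $R$. Then $v(AB)\geq v(A)+v(B)$ and $v(\sigma A)=2v(A)$.

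\begin{proposition}\label{pole}
We have $v(V^{-1}XV)\geq 1-u(\kappa,c)$.
\end{proposition}

\begin{proof}
Since $X^2=0$, we have $X_s^2=0$ and $Q_s^2=1$ for all $s$. Thus $\Omega_s$ is the conjugate of $\Omega_{s-1}$ by $Q_s$. This conjugation fixes every term that commutes with $X_s$, and it lowers the valuation of any other term by at most $2^{1-s}$.

By \eqref{rel2} we have $\Omega_{\kappa-1}=X_0$. By the first relation in \eqref{rel3},
$$
\Omega_\kappa=X_0+C_\kappa z^{-2^{-\kappa}}.
$$
We claim that $v(\Omega_s)\geq-2^{-\kappa}$ for $\kappa\leq s\leq N$. Suppose that $\kappa<s\leq N$ and that the claim holds for $s-1$. The term $C_{s-1}z^{-2^{-\kappa}}$ of $\Omega_{s-1}$ commutes with $X_s$ by \eqref{rel3}. All exponents in $\Omega_{s-1}$ are multiples of $2^{1-s}$, so its other terms have valuation at least $-2^{-\kappa}+2^{1-s}$. The claim for $s$ follows.

Both $\Phi$ and $\Phi^{-1}=(1+X/z)Y^{-1}$ have valuation at least $-1$. From \eqref{lang} we get $2v(V)\geq v(V)-1$, so $v(V)\geq-1$. Likewise $\sigma(V^{-1})=V^{-1}\Phi^{-1}$ gives $v(V^{-1})\geq-1$.

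With $P_0=1$ we have $P_{s-1}\sigma^{-s}(\Phi)=Q_sP_s$. Applying $V=\sigma^{-1}(\Phi)\sigma^{-1}(V)$ repeatedly, we find
$$
V=Q_1Q_2\cdots Q_N\,P_N\,\sigma^{-N}(V).
$$
Hence
$$
V^{-1}XV=\sigma^{-N}(V^{-1})\,P_N^{-1}\,\Omega_N\,P_N\,\sigma^{-N}(V).
$$
The elements $P_N^{\pm1}$ have coefficients in $\F_q$. The right side therefore has valuation at least $-2^{-\kappa}-2\cdot2^{-N}=1-u(\kappa,c)$.
\end{proof}

\begin{proposition}\label{depth}
The homomorphism $\rho'$ has depth at most $u(\kappa,c)$.
\end{proposition}

\begin{proof}
Let $E$ be the field generated over $F'$ by the coordinates of $V$. It is a finite Galois extension, and $\rho'$ is injective on its Galois group $G$. Write $E=l((\pi))$, where $l$ is the residue field. Let $i\geq1$, let $g$ lie in the lower ramification group $G_i$, and put $w=\varphi_{E/F'}(i)$, where $\varphi_{E/F'}$ is the Herbrand function. We must show that $g=1$ if $w>u(\kappa,c)$.

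Let $E\langle T\rangle$ be the ring of power series over $E$ whose coefficients tend to $0$, with the Gauss valuation. It is a complete integral domain. There is a continuous $l$-algebra homomorphism
$$
\iota:E\to E\langle T\rangle,\qquad \iota(\pi)=\pi+T(g\pi-\pi).
$$
It commutes with $\sigma$. It specializes to the identity at $T=0$ and to $g$ at $T=1$.

Write $z=\zeta(\pi)$ with $\zeta\in l[[Z]]$. The series $\zeta(Z)-z\in\OO_E[[Z]]$ has Weierstrass degree $|G_0|$, and it vanishes at $h\pi$ for each $h\in G_0$. It is therefore a unit times $\prod_{h\in G_0}(Z-h\pi)$. Substitute $Z=\iota(\pi)$ and let $v_E=|G_0|\,v$. By \cite[Ch.~IV, \S3, Lemma 3]{Serre},
$$
v(\iota(z)-z)\geq\frac1{|G_0|}\sum_{h\in G_0}\min\{i+1,\ v_E(h\pi-\pi)\}=w+1 .
$$
Consequently $v(\iota(z)^{-1}-z^{-1})\geq w-1$.

Now put $W=V^{-1}\iota(V)$. As $X^2=0$, we have $\Phi^{-1}\iota(\Phi)=1+X(\iota(z)^{-1}-z^{-1})$. Equation \eqref{lang} then gives
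$$
\sigma(W)=(1+B)W,\qquad B=V^{-1}XV\,(\iota(z)^{-1}-z^{-1}).
$$
By Proposition \ref{pole}, $v(B)\geq w-u(\kappa,c)>0$. Hence the product
$$
W_0=(1+B)^{-1}(1+\sigma B)^{-1}(1+\sigma^2B)^{-1}\cdots
$$
converges in $R\otimes E\langle T\rangle$, and it satisfies $\sigma(W_0)=(1+B)W_0$.

It follows that $W_0^{-1}W$ is fixed by $\sigma$. Since $E\langle T\rangle$ is a domain, $W_0^{-1}W$ lies in $R$ and so does not depend on $T$. The element $B$ vanishes at $T=0$ and at $T=1$, because $gz=z$. So $W_0=1$ at both points, and $W$ takes the same value at both. These values are $1$ and $\rho'(g)$. Thus $g=1$.
\end{proof}

It remains to pass from $F'$ to the unramified extension $F$ of $\Q_2$ with the same residue field. Applied directly, Theorem \ref{Del} only compares $G_F/G_F^1$ with $G_{F'}/G_{F'}^1$, which is not enough. We gain the missing range by applying it to an extension of each field.

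\begin{proposition}\label{transfer}
If $f\geq2$, then there is an isomorphism $G_F/G_F^{3/2}\cong G_{F'}/G_{F'}^{3/2}$ that carries the image of $G_F^w$ onto the image of $G_{F'}^w$ for every $w>1$.
\end{proposition}

\begin{proof}
Let $E=F(x)$ and $E'=F'(x')$, where
$$
x^q-x=1/2,\qquad x'^q-x'=1/z .
$$
The elements $\pi=1/x$ and $\pi'=1/x'$ are roots of Eisenstein polynomials. So both extensions are totally ramified of degree $q$. The extension $E'/F'$ is Galois with group $(\F_q,+)$, and $a\in\F_q$ acts by $\pi'\mapsto\pi'/(1+a\pi')$.

Let $v_E$ be the normalized valuation of $E$, so that $v_E(2)=q$ and $v_E(x)=-1$. For $0<j<q$ we have
$$
v_E\Big(\binom qjx^j\Big)\geq q/2 .
$$
Indeed, the binomial coefficient is even for $j=q/2$ and divisible by $4$ otherwise. Let $a\in F$ satisfy $a^q=a$. The displayed bound shows that the polynomial
$$
(x+a+Z)^q-(x+a+Z)-1/2
$$
has integral coefficients, a unit as coefficient of $Z$, and a constant term of valuation at least $q/2$. By Hensel's lemma it has a root in $E$ of valuation at least $q/2$. Thus $E/F$ is Galois, and its automorphisms $\tau_a$ satisfy
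$$
\tau_a(\pi)\equiv\pi/(1+a\pi)\pmod{\pi^{q/2+2}} .
$$

Since $q/2+2\leq q=v_E(2)$, we have $\OO_E/\pi^{q/2+2}=\F_q[\pi]/(\pi^{q/2+2})$. The congruence identifies the Galois group of $E/F$ with $(\F_q,+)$. It also shows that $\pi\mapsto\pi'$ is an isomorphism of the $j$-th truncations of $E$ and $E'$, for $j=q/2+1$, which commutes with the action of this group.

Apply Theorem \ref{Del}. By naturality, we obtain an equivalence, compatible with the action of $(\F_q,+)$, between the finite \'etale $E$-algebras on which $G_E^j$ acts trivially and their counterparts over $E'$. Algebras equipped with a semilinear action of $(\F_q,+)$ therefore correspond as well. By Galois descent, such algebras are the same as finite $G_F/G_E^j$-sets on one side and finite $G_{F'}/G_{E'}^j$-sets on the other. Hence Deligne's isomorphism $G_E/G_E^j\cong G_{E'}/G_{E'}^j$ extends to an isomorphism
$$
G_F/G_E^j\cong G_{F'}/G_{E'}^j .
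$$

Finally, $E/F$ and $E'/F'$ each have a single ramification break, at $1$. For $w>1$ it follows that $G_F^w=G_E^{1+q(w-1)}$ and $G_{F'}^w=G_{E'}^{1+q(w-1)}$. The value $w=3/2$ corresponds to $j$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorems \ref{local} and \ref{criterion}}

We begin with Theorem \ref{local}. Suppose that $f\geq2$. By Proposition \ref{depth}, $\rho'$ has depth at most $u(\kappa,c)<3/2$, so it factors through $G_{F'}/G_{F'}^{3/2}$. Composing it with the isomorphism of Proposition \ref{transfer} gives a homomorphism $\rho$ with the same image and the same bound on the depth.

If $f=1$, take the compositum of $\Q_2(\sqrt{-1})$ with the unramified $\Z_2$-extension of $\Q_2$. It has depth $1$. Let $R$ be the completed group algebra of its Galois group $\Z/2\times\Z_2$. This is the quotient of $\FF_2$ by two relations of degree $2$, and the remaining relations can be taken to be zero. Theorem \ref{local} is proved.

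We now prove Theorem \ref{criterion}, using the notation of Theorem \ref{SK}. For $v\in S$ let $R_v$ and $\rho_v$ be given by Theorem \ref{local}. The image of $\rho_v$ is a pro-$2$ group, so we obtain surjections
$$
\F_2[[\Gamma_v]]\to\F_2[[G_v]]\to R_v .
$$
The first algebra is a power series algebra in $f_v+2$ variables, and $R_v$ is a quotient of $\FF_{f_v+1}$ by an ideal contained in $\m^2$. So the composite map lifts to a surjection $\F_2[[\Gamma_v]]\to\FF_{f_v+1}$. After a change of variables, this surjection sends one variable to $0$ and the others to the variables of $\FF_{f_v+1}$. The kernel $J_v$ of $\F_2[[\Gamma_v]]\to R_v$ is therefore generated by
\begin{itemize}
\item one element of degree at least $1$,
\item $\kappa_vf_v$ elements of degree at least $2$, and
\item $c_vf_v$ elements of degree at least $3$.
\end{itemize}
Also, $J_v$ contains $r-1$ for every relation $r$ of $G_v$.

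Let $J$ be the ideal of $\F_2[[\Gamma]]$ generated by the $\lambda_v(J_v)$ and by the elements $r-1$, where $r$ runs through the further relations in Theorem \ref{SK}. These last elements have degree at least $2$, because the presentation of $G_S$ is minimal. The maps $\lambda_v$ do not lower degrees. The polynomial of Theorem \ref{GSV} for $\mathcal R=\F_2[[\Gamma]]/J$ is thus at most
$$
1-\Big(\sum_{v\in S}(f_v+1)-\frac d2+\beta\Big)t+|S|\,t+\beta t^2+\sum_{v\in S}f_v(\kappa_vt^2+c_vt^3).
$$
Since $\beta t^2\leq\beta t$, this is at most
$$
1+\frac d2\,t-\sum_{v\in S}f_v(t-\kappa_vt^2-c_vt^3),
$$
which is negative by \eqref{crit}. So $\mathcal R$ is infinite.

By Theorem \ref{SK}, the map $\Gamma\to\mathcal R^\times$ factors through $G_S$. Its image spans a dense subspace of $\mathcal R$ and is therefore infinite. Let $M$ be the corresponding extension of $K$. By construction the map $G_v\to\mathcal R^\times$ factors through $\rho_v$, so $M/K$ has depth at most $u_v$ at $v$. The bound on the root discriminant follows from \eqref{rdbound}. This proves part (1).

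For part (2), replace each $R_v$ by $R_v/\m^\ell$. This adds $(f_v+1)^\ell$ relations of degree $\ell$, and it increases the polynomial by $\sum_v((f_v+1)t)^\ell$. For large $\ell$ the polynomial is still negative. The decomposition group at $v$ is now a quotient of a subgroup of the finite group $(R_v/\m^\ell)^\times$. \hfill$\blacksquare$

\section{A user's guide to wild towers}\label{guide}

To apply Theorem \ref{criterion} one needs to know only the degree of $K$ and the residue degrees above $2$. In particular, every field of large enough degree in which $2$ is unramified will do.

\begin{corollary}\label{every}
Let $\kappa\geq2$, and let $K$ be any totally complex field of degree $d\geq20\kappa$ in which $2$ is unramified. Then $K$ has an infinite pro-$2$ extension that is unramified outside $2$ and has depth at most $1+3\cdot2^{-\kappa-1}$ at every prime above $2$.
\end{corollary}

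\begin{proof}
Let $S$ contain all primes above $2$, and take $\kappa_v=\kappa$, $c_v=3$ and $t=1/(4\kappa)$. Then
$$
\frac t2-\kappa t^2-3t^3=\frac1{16\kappa}\Big(1-\frac3{4\kappa^2}\Big)>\frac1{20\kappa}\geq\frac1d ,
$$
and this is \eqref{crit}.
\end{proof}

\begin{remark}
The depth in Corollary \ref{every} tends to $1$ exponentially fast in $d$, but it cannot in general be replaced by $1$. Suppose that $2$ is inert in $K$ and that $K$ has odd class number. Then every finite Galois $2$-extension of $K$ unramified outside $2$ is totally ramified. If it has depth at most $1$, its Galois group embeds in the additive group of the residue field, so its degree is at most $2^d$.
\end{remark}

\subsection{Finding a good base field}

Ray class fields of fields of small degree are a classical source of small discriminants. The following one can be described by hand.

\begin{proposition}\label{base}
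There is a totally complex field $K$ of degree $162$ with
$$
\rd(K)\leq3^{35/18}\cdot19^{1/3}<22.6
$$
in which $2$ is unramified, and in which the primes above $2$ either all have residue degree $6$ or all have residue degree $18$.
\end{proposition}

\begin{proof}
Let $\mathfrak q$ be a prime of norm $19$ in $\Q(\sqrt{-3})$. This field has class number $1$. Its six units map onto the subgroup of cubes $\{\pm1,\pm7,\pm8\}$ of $\F_{19}^\times$. The ray class field $k$ of conductor $\mathfrak q$ is therefore a cyclic cubic extension, and $|d(\OO_k/\Z)|=3^3\cdot19^2$.

Modulo $\mathfrak q$ we have $\sqrt{-3}\equiv\pm4$, and neither $\pm4$ nor $2$ is a cube. So $\mathfrak P=\sqrt{-3}\,\OO_k$ is a prime of norm $27$, and $2\OO_k$ is a prime of norm $64$.

The group $(1+\mathfrak P)/(1+\mathfrak P^3)$ has order $3^6$. It has exponent $3$, because $3\in\mathfrak P^2$. Thus $(\OO_k/\mathfrak P^3)^\times$ has $3$-rank $6$. The unit group of $k$ has three generators. Hence the ray class group of $k$ modulo $\mathfrak P^3$ has a subgroup of $3$-rank at least $3$, and so it has a quotient isomorphic to $(\Z/3)^3$. Let $K/k$ be the corresponding extension. It has degree $6\cdot27=162$ over $\Q$.

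Each of the $26$ non-trivial characters of $K/k$ has conductor dividing $\mathfrak P^3$. The conductor-discriminant formula gives
$$
\rd(K)\leq(3^3\cdot19^2)^{1/6}\cdot27^{78/162}=3^{35/18}\cdot19^{1/3}.
$$
The prime $2\OO_k$ is unramified in $K$, and its Frobenius element has order $1$ or $3$.
\end{proof}

We can now prove Theorem \ref{main}. Let $K$ be as in Proposition \ref{base}. In either case we can choose disjoint sets $S_1$ and $S_2$ of primes above $2$ whose residue degrees add up to $90$ and $36$. We use the parameters in Table \ref{par}.

\begin{table}[h]
\caption{Local conditions on $S=S_1\cup S_2$}\label{par}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $\sum f_v$ & $\kappa_v$ & $c_v$ & $u_v$\\ \hline
$S_1$ & $90$ & $4$ & $6$ & $1+17/256$\\ \hline
$S_2$ & $36$ & $3$ & $7$ & $1+33/256$\\ \hline
\end{tabular}
\end{table}

As $d/2=81$, condition \eqref{crit} reads
$$
1-45t+468t^2+792t^3<0 .
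$$
At $t=1/24$ the left side equals $-1/192$. Moreover $(f_v+1)t\leq19/24<1$. Both parts of Theorem \ref{criterion} therefore apply, and we obtain an infinite pro-$2$ extension $M/K$ with finite decomposition groups at $S$. We have
$$
\frac1d\sum_{v\in S}f_v(1+u_v)=\frac1{162}\Big(90\cdot\frac{529}{256}+36\cdot\frac{545}{256}\Big)=\frac{415}{256}.
$$
So every number field $K'$ between $K$ and $M$ satisfies
\begin{equation}\label{tower}
\rd(K')\leq2^{415/256}\cdot3^{35/18}\cdot19^{1/3}=69.500\ldots
\end{equation}

Choose one decomposition group for each $v\in S$. These are finitely many finite groups, so some open normal subgroup of ${\rm Gal}(M/K)$ meets all of them trivially. Let $K'$ be its fixed field. Then $M/K'$ is an infinite unramified pro-$2$ extension, so $K'$ has an infinite Hilbert $2$-class field tower. This proves Theorem \ref{main} and \eqref{record}. \hfill$\blacksquare$

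\subsection{Minimum determinant bounds from discriminant bounds}

Since the decomposition groups in our tower are finite, the primes at which the division algebra ramifies can be chosen so that they cost nothing asymptotically.

\begin{corollary}\label{coding}
There is an absolute constant $B$ with the following property. For every $n\geq1$ and every $m=81\cdot2^j$, $j\geq0$, there is a lattice $L\subset M_{n\times nm}(\C)$ of rank $2mn^2$, coming from a maximal order in a division algebra, such that
$$
\delta(L)^{2/mn}\geq\frac{2}{69.51}\,B^{-1/m}.
$$
\end{corollary}

\begin{proof}
An infinite pro-$2$ group has open subgroups of every index $2^j$. So $M$ has a subfield $K'\supset K$ of degree $2m$ over $\Q$. The decomposition groups at $S$ are finite, so every prime of $K'$ above $S$ has norm at most some constant $B$ independent of $j$. There are at least two such primes. Now apply \eqref{gain} and \eqref{tower}.
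\end{proof}

\begin{remark}
By \cite[Theorem 4.1]{LV}, lattices with minimum determinant $1$ and $vol(L)^{1/mn^2}\leq C_L$ achieve every rate below
$$
\mu+n\Big(\log_2 P-\log_2 C_L+\log_2\frac{\pi e}{4n^2}\Big)
$$
when there are at least $n$ receive antennas. Here $P$ is the power and $\mu$ is the limiting average of $\log_2\det(H_i^\dagger H_i)$. The codes in \cite{LV} have $C_L$ close to $46.2\cdot23^{(n-1)/10n}$. Corollary \ref{coding} allows $C_L=34.76$ for every $n$.
\end{remark}

Under GRH, the asymptotic coding gain of the codes in Proposition \ref{codes} cannot exceed $2/44.76$. Table \ref{compare} shows how far each tower is from this benchmark, counting only the contribution of the center.

\begin{table}[h]
\caption{Totally complex towers and their distance from the GRH benchmark}\label{compare}
\centering
\begin{tabular}{|l|c|c|}
\hline
Tower & Root discriminant & Loss in coding gain\\ \hline
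Martinet \cite{Martinet} & $92.37$ & $3.15$ dB\\ \hline
Hajir--Maire \cite{HM2} & $82.11$ & $2.63$ dB\\ \hline
Hajir--Maire--Ramakrishna \cite{HMR} & $78.43$ & $2.44$ dB\\ \hline
Theorem \ref{main} & $69.51$ & $1.91$ dB\\ \hline
\end{tabular}
\end{table}

\end{document}
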